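\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newcommand{\n}{\mathbf{n}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\Sg}{\mathcal{S}}
\newcommand{\Lop}{\mathcal{L}}

\title{Nodal Domains of Vibrating Plates}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
For a free, hinged or clamped plate of any piecewise smooth shape, we prove that the $j$-th eigenfunction has at least $j^{1/4}(\log j)^{-2-\varepsilon}$ nodal domains for almost all $j$. The same holds for the buckling problem, and hence for the stream functions of Stokes modes in simply connected domains. For a free plate with non-zero Poisson ratio, which is the case of Chladni figures, we also obtain $\gg j^{1/2}$ nodal domains for infinitely many $j$.
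\end{abstract}
\maketitle

\section{Introduction}
The nodal domains of a continuous real function $u$ on a planar domain $\Omega$ are the connected components of $\{x\in\Omega: u(x)\neq0\}$. We write $\N(u)$ for their number. For the eigenfunctions of a membrane, the basic result is an upper bound.

\begin{theorem}[Courant, \cite{CH}]
If $u_j$ is the $j$-th Dirichlet eigenfunction of the Laplacian on a bounded domain, then $\N(u_j)\le j$.
\end{theorem}

Lower bounds are more delicate. Stern found infinitely many eigenfunctions of the square with only two nodal domains (see \cite{BH}), and Hoffmann-Ostenhof \cite{HO} asked whether $\N(u_j)$ must at least be unbounded. Ghosh--Reznikov--Sarnak \cite{GRS} and Jung--Zelditch \cite{JZ} approached questions of this kind by counting sign changes along a fixed curve. They compare the integrals of an eigenfunction over arcs, which are small, with the integrals of its absolute value. The latter are bounded below using arithmetic or quantum ergodicity. For planar domains this led to the following theorem.

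\begin{theorem}[Hezari, \cite{Hez}]
Let $\Omega$ be a piecewise smooth planar domain with ergodic billiard flow. For any orthonormal basis $(u_j)$ of Dirichlet or Neumann eigenfunctions of the Laplacian, $\N(u_j)\to\infty$ along a set of indices of density one.
\end{theorem}

The patterns in Chladni's experiments are nodal sets of plates, which obey an equation of fourth order (see \cite{GK}). For plates there are upper bounds for the length of the nodal set, due to Kukavica \cite{Kuk} and Lin--Zhu \cite{LZ}. Coffman \cite{Cof} showed that an eigenfunction can change sign infinitely often near a clamped right angle. Apart from such corner effects and separable examples, we know of no result showing that the number of nodal domains of a plate is unbounded. In this paper we answer Hoffmann-Ostenhof's question for all piecewise smooth plates, with a power rate and with no dynamical assumption.

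Throughout, $\Omega\subset\mathbb R^2$ is a bounded connected Lipschitz domain. Its boundary is a finite union of compact $C^\infty$ arcs or closed curves, the \emph{sides}, which meet only at their endpoints, the \emph{corners}. Fix a Poisson ratio $\sigma\in(-1,1)$ and let
$$Q(u,w)=\int_\Omega\Big((1-\sigma)\,\nabla^2u:\nabla^2w+\sigma\,\Delta u\,\Delta w\Big)\,dx .$$
An eigenfunction of the plate with frequency $\lambda\ge0$ is a non-zero $u\in\mathcal V$ such that
$$Q(u,w)=\lambda^4\int_\Omega uw\,dx\qquad(w\in\mathcal V).$$
The three classical cases are
\begin{enumerate}
\item[(F)] the free plate, $\mathcal V=H^2(\Omega)$;
\item[(H)] the hinged plate, $\mathcal V=H^2(\Omega)\cap H^1_0(\Omega)$;
\item[(C)] the clamped plate, $\mathcal V=H^2_0(\Omega)$.
\end{enumerate}
We also consider
\begin{enumerate}
\item[(B)] the buckling problem, in which $\mathcal V=H_0^2(\Omega)$ and the equation is $Q(u,w)=\lambda^2\int_\Omega\nabla u\cdot\nabla w\,dx$.
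\end{enumerate}
In each case, let $(u_j)$ be any real orthogonal eigenbasis, with frequencies $\lambda_1\le\lambda_2\le\cdots$. In case (B), orthogonality refers to $Q$. Implied constants may depend on $\Omega$ and $\sigma$, but not on the basis.

\begin{theorem}\label{main}
In each of the cases \textup{(F), (H), (C), (B)}, for all $n\ge2$ and $K\ge1$,
$$\#\{j\le n:\ \N(u_j)\le K\}\ll K\,n^{3/4}(\log n)^2 .$$
In particular, for every $\varepsilon>0$, the inequality
$$\N(u_j)\ge j^{1/4}(\log j)^{-2-\varepsilon}$$
holds for a set of indices of density one.
\end{theorem}

A free edge carries waves that decay exponentially into the plate. They give a larger exponent along a subsequence.

\begin{theorem}\label{edge}
In case \textup{(F)} with $\sigma\ne0$, for all $n\geq 1$,
$$\max_{j\le n}\N(u_j)\gg n^{1/2}.$$
\end{theorem}

\begin{remark}
The exceptional set in Theorem \ref{main} cannot be removed, since Stern's functions are also eigenfunctions of the hinged square.
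\end{remark}

\begin{remark}
If $\Omega$ is simply connected, the eigenfunctions of (B) are the stream functions of the eigenfields of the Stokes operator with the no-slip condition (see \cite{Kel}). Each nodal domain is a recirculation cell and contains a stagnation point, so Theorem \ref{main} bounds the number of these from below.
\end{remark}

\begin{remark}
We count only nodal domains that reach the boundary, and we do not claim that either exponent is optimal for $\N(u_j)$. Both theorems are proved for the number of sign changes along $\partial\Omega$. For that quantity, the separated eigenbasis of the disc shows that the order $n^{1/2}$ in Theorem \ref{edge} is best possible.
\end{remark}

\subsection{Preliminaries}
We write $\|\cdot\|$ for the norm of $L^2(\Omega)$, $s$ for arc length on $\partial\Omega$, and $\tau,\n$ for the unit tangent and outer normal. We normalise eigenfunctions by $\|u\|=1$ in cases (F), (H), (C). In case (B) we take $\|\nabla u\|=\lambda$, so that $\|\Delta u\|=\lambda^2$. We have
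$$Q(w,w)\asymp\|\nabla^2w\|^2,$$
and $Q(u,w)=\int_\Omega\Delta u\,\Delta w$ on $H_0^2(\Omega)$. The min-max principle gives the standard bounds $\lambda_j\asymp j^{1/2}$ for $j\ge4$. Eigenfunctions are smooth up to the boundary away from the corners, and satisfy $\Lop_\lambda u=0$ in $\Omega$, where
$$\Lop_\lambda=\begin{cases}\lambda^{-4}\Delta^2-1&\text{in cases (F), (H), (C),}\\ \lambda^{-4}\Delta^2+\lambda^{-2}\Delta&\text{in case (B).}\end{cases}$$

The \emph{boundary value} of an eigenfunction $u$ is its first normal derivative that is not forced to vanish:
$$v=\lambda^{-m}\partial_\n^m u\big|_{\partial\Omega},\qquad
m=\begin{cases}0&\text{in case (F),}\\1&\text{in case (H),}\\2&\text{in cases (C), (B).}\end{cases}$$
We put $v=0$ at the corners. The boundary consists of $b$ Jordan curves. Traversing them one after another, we identify $\partial\Omega$ with an interval $[0,\ell)$. Let $\Sg(u)\le\infty$ be the least number of subintervals in a partition of $[0,\ell)$ on each of which $v\ge0$ or $v\le0$.

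We shall use the following inequalities, valid on Lipschitz domains (see \cite[Ch.~1]{Gri}). For $\Lambda\ge1$,
\begin{equation}\label{interp}
\Lambda\|\nabla w\|\ll\Lambda^2\|w\|+\|\nabla^2w\|,\qquad \sup_\Omega|w|^2\ll\|w\|\,\|w\|_{H^2(\Omega)},
\end{equation}
\begin{equation}\label{trace}
\|w\|^2_{L^2(\partial\Omega)}\ll\|w\|\,\|w\|_{H^1(\Omega)} .
\end{equation}
Also, extension by zero is bounded from $H^{1/4}(\Omega)$ to $H^{1/4}(\mathbb R^2)$.

If $w\in H^2(\Omega)$, and $\Psi\in C^4(\overline\Omega)$ vanishes near the corners, two integrations by parts give
\begin{equation}\label{green}
\int_\Omega w\,\Delta^2\Psi\,dx-Q(w,\Psi)=\int_{\partial\Omega}\big(w\,V\Psi-\partial_\n w\,M\Psi\big)\,ds,
\end{equation}
where
$$M\Psi=\Delta\Psi-(1-\sigma)\nabla^2\Psi(\tau,\tau),\qquad
V\Psi=\partial_\n\Delta\Psi+(1-\sigma)\,\partial_s\big(\nabla^2\Psi(\n,\tau)\big).$$

From now on $\Lambda$ is sufficiently large in terms of $\Omega$ and $\sigma$. Let $d(x)$ be the distance from $x$ to the nearest corner, with $d=\infty$ if there is none. We set
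$$J=\{j:\Lambda\le\lambda_j\le2\Lambda\},$$
$$\Gamma=\{x\in\partial\Omega: d(x)\ge1/\Lambda\},\qquad Z=\{x\in\overline\Omega: d(x)\le2/\Lambda\}.$$
All interior angles lie strictly between $0$ and $2\pi$. Hence there is $c>0$ such that, if $x\in\partial\Omega$ and $d(x)\ge1/(2\Lambda)$, the disc $B(x,2c/\Lambda)$ meets $\partial\Omega$ in a single smooth arc. After dilation by $\Lambda$, these arcs are uniformly smooth. Write $B_x=\Omega\cap B(x,c/\Lambda)$. We need two standard elliptic estimates at this scale.

\begin{lemma}[\cite{ADN}, \cite{GT}]\label{elliptic}
\leavevmode
\begin{enumerate}
\item[\textup{(a)}] Suppose that $w\in\mathcal V$, $f\in L^2(\Omega)$, and $Q(w,\varphi)=\int_\Omega f\varphi$ for all $\varphi\in\mathcal V$. Then, for $x\in\Gamma$ and $|\alpha|\le2$,
$$\Lambda^{-|\alpha|}|\partial^\alpha w(x)|\ll\Lambda\Big(\Lambda^{-4}\|f\|_{L^2(B_x)}+\sum_{i=0}^2\Lambda^{-i}\|\nabla^iw\|_{L^2(B_x)}\Big).$$
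\item[\textup{(b)}] Let $0\le\kappa\le2\Lambda$. Let $F$ be continuous on $\partial\Omega$ and smooth on each side, with $\partial_s^iF\ll\Lambda^i$ for $0\le i\le5$. Then the solution of $\Delta E=\kappa^2E$ in $\Omega$, $E=F$ on $\partial\Omega$, satisfies
$$\partial^\alpha E(x)\ll\Lambda^{|\alpha|}\qquad\big(|\alpha|\le4,\ x\in\overline\Omega,\ d(x)\ge1/\Lambda\big).$$
\end{enumerate}
\end{lemma}
\begin{proof}
Dilate by $\Lambda$. Part (a) is then the local $H^4$ estimate for a coercive boundary problem at a smooth boundary point, followed by the embedding $H^4\subset C^2$. In part (b), the maximum principle gives $E\ll1$, and the interior and boundary Schauder estimates bound the derivatives.
\end{proof}

\subsection{Summary}
In section \ref{sieve} we prove a large sieve inequality for the integrals of the $v_j$ over arcs, in a maximal form that allows the arcs to depend on $j$ (Proposition \ref{maximal}). It shows that boundary values with few sign changes have small $L^1$ norm on average. In section \ref{estimates} we bound these norms from below. Proposition \ref{lower} treats individual eigenfunctions. Its proof inverts $\Lop_\lambda^2$ in the plane, and uses solutions of $\Delta E=\kappa^2E$ to remove the boundary data other than $v$. Proposition \ref{edgeprop} gives a stronger bound in mean square for the free plate. In section \ref{proofs} we pass from sign changes to nodal domains and compare the upper and lower bounds.

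\section{A Maximal Large Sieve Inequality}\label{sieve}
The influence of the corners on an eigenfunction will be measured by
$$e(u)=\Lambda^2\int_Z|u|\,dx+\int_{\Gamma\cap Z}|\partial_\n u|\,ds .$$
Part (a) of the next lemma takes the place of the Kuznecov sum formula \cite{Zel} used in \cite{JZ}. We need only an upper bound, but it has to be uniform in the arc.

\begin{lemma}\label{periods}
\leavevmode
\begin{enumerate}
\item[\textup{(a)}] For every interval $I\subset[0,\ell)$,
$$\sum_{j\in J}\Big|\int_{I\cap\Gamma}v_j\,ds\Big|^2\ll\min\big(\Lambda|I|,\ \Lambda^2|I|^2\big).$$
\item[\textup{(b)}] We have $\sum_{j\in J}e(u_j)^2\ll\Lambda^2$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $w=\sum_{j\in J}a_ju_j$, with $a_j$ real and $\sum a_j^2\le1$. The hypothesis of Lemma \ref{elliptic}(a) holds with $f=\sum a_j\lambda_j^4u_j$ in cases (F), (H), (C), and with $f=-\sum a_j\lambda_j^2\Delta u_j$ in case (B). By orthogonality and \eqref{interp},
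$$\|f\|\ll\Lambda^4,\qquad\|\nabla^2w\|\ll\Lambda^2,\qquad\|\nabla w\|\ll\Lambda .$$
In the first three cases we also have $\|w\|\le1$. In case (B), $w$ vanishes on the boundary, so Poincar\'e's inequality gives $\|w\|_{L^2(B_x)}\ll\Lambda^{-1}\|\nabla w\|_{L^2(B_x)}$. A given point of $\Omega$ lies in $B_x$ for a set of $x\in\Gamma$ of length $O(1/\Lambda)$. Therefore Lemma \ref{elliptic}(a) gives, for $|\alpha|\le2$,
\begin{equation}\label{wbound}
\sup_\Gamma\Lambda^{-|\alpha|}|\partial^\alpha w|\ll\Lambda,\qquad\int_\Gamma\big|\Lambda^{-|\alpha|}\partial^\alpha w\big|^2ds\ll\Lambda .
\end{equation}
Apply this with $a_j$ replaced by $(\Lambda/\lambda_j)^ma_j$. Using the Cauchy--Schwarz inequality with the second bound, we get
$$\Big|\sum_{j\in J}a_j\int_{I\cap\Gamma}v_j\,ds\Big|\ll\min\big(\Lambda|I|,\ \Lambda^{1/2}|I|^{1/2}\big).$$
Part (a) follows by duality.

We next show that $w\ll\Lambda$ on $Z$. In cases (F), (H), (C) this follows from \eqref{interp}. In case (B), extend $w$ by zero to an element of $H^2(\mathbb R^2)$. It vanishes on a fixed proportion of the disc of radius $2/\Lambda$ about each corner. On that disc, the Poincar\'e and Sobolev inequalities give $w\ll\Lambda^{-1}\|\nabla^2w\|\ll\Lambda$. By duality, this bound and \eqref{wbound} give
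$$\sum_{j\in J}u_j(x)^2\ll\Lambda^2\quad(x\in Z),\qquad\sum_{j\in J}\big(\partial_\n u_j(x)\big)^2\ll\Lambda^4\quad(x\in\Gamma).$$
The area of $Z$ is $O(\Lambda^{-2})$ and the length of $\Gamma\cap Z$ is $O(\Lambda^{-1})$. Part (b) now follows from Minkowski's integral inequality.
\end{proof}

For an integer $N\ge1$, define
$$A_N(v)=\sup\sum_{i=1}^N\Big|\int_{I_i\cap\Gamma}v\,ds\Big|,$$
where the supremum is over disjoint, possibly empty, intervals $I_1,\dots,I_N\subset[0,\ell)$. Taking intervals of constant sign, we see that
\begin{equation}\label{fewsigns}
\|v\|_{L^1(\Gamma)}=A_N(v)\qquad\text{if }\Sg(u)\le N .
\end{equation}
We estimate $A_N$ by the Rademacher--Menshov dyadic decomposition. Lewko--Lewko \cite{LL} used the same device to prove a variational form of the classical large sieve.

\begin{proposition}\label{maximal}
For $1\le N\le\Lambda$,
$$\sum_{j\in J}A_N(v_j)^2\ll\Lambda N\log^2(2\Lambda/N).$$
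\end{proposition}
\begin{proof}
For $k\ge0$, let $\mathcal D_k$ be the partition of $[0,\ell)$ into $2^k$ equal intervals, and put
$$s_{j,k}=\Big(\sum_{I\in\mathcal D_k}\Big|\int_{I\cap\Gamma}v_j\,ds\Big|^2\Big)^{1/2}.$$
Lemma \ref{periods}(a) gives $\sum_{j\in J}s_{j,k}^2\ll\Lambda\min(1,2^{-k}\Lambda)$.

Up to a null set, any interval is a disjoint union of dyadic intervals, with at most two from each $\mathcal D_k$. Thus $N$ disjoint intervals use at most $\min(2N,2^k)$ members of $\mathcal D_k$, none of them twice. By the Cauchy--Schwarz inequality,
$$A_N(v_j)\le\sum_{k\ge0}\min(2N,2^k)^{1/2}s_{j,k}.$$
Hence
$$\Big(\sum_{j\in J}A_N(v_j)^2\Big)^{1/2}\ll\Lambda^{1/2}\sum_{k\ge0}\min(N,2^k)^{1/2}\min(1,2^{-k}\Lambda)^{1/2}.$$
In the last sum, the terms with $2^k<N$ or $2^k>\Lambda$ form geometric series with total $O(N^{1/2})$. There are $O(\log(2\Lambda/N))$ other terms, each equal to $N^{1/2}$.
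\end{proof}

\section{Estimates for the Boundary Values}\label{estimates}
Let $u$ be a normalised eigenfunction with frequency $\lambda\in[\Lambda,2\Lambda]$ and boundary value $v$. For $\Phi\in C^\infty(\mathbb R^2)$, put
$$T(\Phi)=\int_\Omega u\,\Lop_\lambda\Phi\,dx,\qquad
\|\Phi\|_*=\max_{|\alpha|\le7}\lambda^{-|\alpha|}\sup_\Omega|\partial^\alpha\Phi| .$$
Since $\Lop_\lambda u=0$ in $\Omega$, the distribution $T$ is supported on the boundary. It involves two boundary data of $u$, and only $v$ determines the sign of $u$ nearby. We first remove the other one.

\begin{lemma}\label{functional}
For every $\Phi\in C^\infty(\mathbb R^2)$ we have $T(\Phi)\ll\eta\,\|\Phi\|_*$, where
$$\eta=\lambda^{-1}\|v\|_{L^1(\Gamma)}+\lambda^{-2}e(u)+\lambda^{-3/2}.$$
\end{lemma}
\begin{proof}
Assume that $\|\Phi\|_*\le1$. Choose a smooth function $\chi$ that vanishes where $d\le1/\Lambda$, equals $1$ where $d\ge2/\Lambda$, and satisfies $\partial^\alpha\chi\ll_\alpha\Lambda^{|\alpha|}$. Let $\kappa=0$ in case (B), and $\kappa=\lambda$ otherwise. Let $E$ be as in Lemma \ref{elliptic}(b), for a function $F$ to be chosen. In every case $\Lop_\lambda E=0$. Put
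$$\Psi=\chi\,(\Phi-E).$$
Then $\Psi\in C^4(\overline\Omega)$ vanishes near the corners, and $\partial^\alpha\Psi\ll\lambda^{|\alpha|}$ for $|\alpha|\le4$. The functions $\Lop_\lambda\Psi$ and $\Lop_\lambda\Phi$ are $O(1)$, and they agree outside $Z$. Therefore
\begin{equation}\label{reduce}
T(\Phi)=\int_\Omega u\,\Lop_\lambda\Psi\,dx+O\big(\lambda^{-2}e(u)\big).
\end{equation}

\emph{Cases \textup{(C)} and \textup{(B)}.} Take $F=\Phi|_{\partial\Omega}$, so that $\Psi=0$ on $\partial\Omega$. The function $u$ is smooth on the support of $\Psi$. On the sides we have $u=\partial_\n u=0$, and so $\Delta u=\lambda^2v$. Green's identity gives
$$\lambda^4\int_\Omega u\,\Lop_\lambda\Psi\,dx=\int_\Gamma\Delta u\;\partial_\n\Psi\,ds\ll\lambda^3\|v\|_{L^1(\Gamma)}.$$

\emph{Case \textup{(H)}.} Take the same $F$. Then $\Psi\in\mathcal V$, so $Q(u,\Psi)=\lambda^4\int_\Omega u\Psi$. Since $u=0$ on the boundary, \eqref{green} gives
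$$\lambda^4\int_\Omega u\,\Lop_\lambda\Psi\,dx=-\int_\Gamma\partial_\n u\;M\Psi\,ds\ll\lambda^3\|v\|_{L^1(\Gamma)}.$$

\emph{Case \textup{(F)}.} Here we choose $F$ to make $M\Psi$ small. On each boundary curve, $g=\lambda^{-2}\chi\,M\Phi$ is a smooth periodic function of $s$, with $\partial_s^ig\ll\lambda^i$ for $i\le5$. Let $F$ be its convolution with $(2h)^{-1}e^{-|s|/h}$, where $h=\sqrt{1-\sigma}/\lambda$. Then $F$ satisfies the same bounds, and
$$\lambda^2F-(1-\sigma)\,\partial_s^2F=\lambda^2g .$$
On $\Gamma$, the functions $\nabla^2E(\tau,\tau)$ and $\partial_s^2F$ differ by the curvature times $\partial_\n E$, which is $O(\lambda)$. Since $\Delta E=\lambda^2E$, we obtain $ME=\chi M\Phi+O(\lambda)$ on $\Gamma$. Hence $M\Psi\ll\lambda$ on $\Gamma\setminus Z$, while $M\Psi\ll\lambda^2$ on $\Gamma\cap Z$. Again $\Psi\in\mathcal V$, and \eqref{green} gives
\begin{align*}
\lambda^4\int_\Omega u\,\Lop_\lambda\Psi\,dx&=\int_\Gamma\big(u\,V\Psi-\partial_\n u\,M\Psi\big)\,ds\\
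&\ll\lambda^3\|v\|_{L^1(\Gamma)}+\lambda^2e(u)+\lambda\|\partial_\n u\|_{L^2(\partial\Omega)}.
\end{align*}
Applying \eqref{trace} to $\nabla u$, we see that the last norm is $O(\lambda^{3/2})$.

In all four cases the lemma now follows from \eqref{reduce}.
\end{proof}

The next proposition is a boundary counterpart of the interior $L^1$ lower bound of Sogge--Zelditch \cite{SZ} for Laplace eigenfunctions.

\begin{proposition}\label{lower}
For all but $O(\Lambda^{1/2})$ indices $j\in J$,
$$\|v_j\|_{L^1(\Gamma)}\gg\Lambda^{-1/4}.$$
If $\partial\Omega$ has no corners, there are no exceptions.
\end{proposition}
\begin{proof}
Let $u=u_j$, extended by zero to $\mathbb R^2$. Let $p(\xi)=1$ in cases (F), (H), (C), and $p(\xi)=|\xi|^2$ in case (B). Our normalisation says that
$$(2\pi)^{-2}\int_{\mathbb R^2}p(\xi/\lambda)\,|\hat u(\xi)|^2\,d\xi=1 .$$
For $L\geq1$, the region $|\xi|>L\lambda$ contributes $O(L^{-1/2})$. In the first three cases this is because $\|u\|_{H^{1/4}(\mathbb R^2)}\ll\|u\|^{3/4}\|u\|_{H^1(\Omega)}^{1/4}\ll\lambda^{1/4}$. In case (B) it is because $u\in H^2(\mathbb R^2)$ and $\|\Delta u\|=\lambda^2$.

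Fix a large $L$, and a real even Schwartz function $\phi$ with $\hat\phi\ge0$ everywhere and $\hat\phi=1$ on $|\xi|\le L$. Put $k=\phi$ in the first three cases, and $k=-\Delta\phi$ in case (B). Then
\begin{equation}\label{mass}
\int_\Omega\int_\Omega u(x)u(y)\,\lambda^2k\big(\lambda(x-y)\big)\,dx\,dy\ge\frac12 .
\end{equation}

We now construct a smooth function $R$ on $\mathbb R^2$ such that
\begin{equation}\label{kernel}
\Lop_1^2R=k,\qquad\partial^\alpha R(x)\ll_\alpha(1+|x|)^{1/2}.
\end{equation}
With $Y_0,Y_1$ the Bessel functions of the second kind, let
$$G_0=\frac1{2\pi}\log|x|,\qquad G_1=\frac14Y_0(|x|),\qquad G_2=\frac18|x|\,Y_1(|x|).$$
These functions are locally integrable and $O(|x|^{1/2})$ at infinity. They satisfy
$$\Delta G_0=\delta,\qquad(\Delta+1)G_1=\delta,\qquad(\Delta+1)G_2=G_1 .$$
In cases (F), (H), (C) we have $\Lop_1^2=(\Delta+1)^2(1-\Delta)^2$, and we take
$$R=G_2*(1-\Delta)^{-2}\phi .$$
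In case (B) we have $\Lop_1^2=\Delta^2(\Delta+1)^2$. The identity $(z+1)^2-z(z+1)-z=1$ shows that $G_0-G_1-G_2$ is a fundamental solution of $\Delta(\Delta+1)^2$, and we take
$$R=-(G_0-G_1-G_2)*\phi .$$
In both formulas the derivatives can be placed on the Schwartz factor, which proves \eqref{kernel}.

Let $R_\lambda(x)=\lambda^2R(\lambda x)$, and define
$$\Theta(x)=T\big(R_\lambda(x-\cdot)\big)=\int_\Omega u(y)\,(\Lop_\lambda R_\lambda)(x-y)\,dy .$$
By \eqref{kernel}, the left side of \eqref{mass} equals $T(\Theta)$. Since $\Omega$ is bounded, \eqref{kernel} also gives
$$\big\|(\partial^\alpha R_\lambda)(x-\cdot)\big\|_*\ll\lambda^{|\alpha|+5/2}\qquad(x\in\Omega,\ |\alpha|\le7).$$
Lemma \ref{functional} then shows that $\|\Theta\|_*\ll\eta\lambda^{5/2}$. A second application gives
$$\frac12\le T(\Theta)\ll\eta^2\lambda^{5/2}.$$
Thus $\eta\gg\lambda^{-5/4}$. For large $\Lambda$ the term $\lambda^{-3/2}$ in $\eta$ can be discarded, and so
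$$\|v\|_{L^1(\Gamma)}+\Lambda^{-1}e(u)\gg\Lambda^{-1/4}.$$
The asserted bound follows unless $e(u_j)\gg\Lambda^{3/4}$. By Lemma \ref{periods}(b), this happens for $O(\Lambda^{1/2})$ indices. If there are no corners, then $e(u_j)=0$.
\end{proof}

For the free plate we use the flexural edge wave found by Konenkov \cite{Kon}.

\begin{proposition}\label{edgeprop}
In case \textup{(F)} with $\sigma\ne0$,
$$\sum_{j\in J}\|v_j\|_{L^1(\Gamma)}^2\gg\Lambda^2 .$$
\end{proposition}
\begin{proof}
We first recall the wave on the half-plane $\{(s,r):r>0\}$. Put $\rho=1-\sigma\in(0,2)$. The function
$$t\longmapsto(\rho+t)^2\sqrt{1-t}-(\rho-t)^2\sqrt{1+t}$$
vanishes at $t=0$, with derivative $4\rho-\rho^2>0$, and it equals $-\sqrt2\,\sigma^2<0$ at $t=1$. Fix a zero $t\in(0,1)$, and let
$$W(s,r)=e^{is}\Big((\rho+t)e^{-r\sqrt{1-t}}-(\rho-t)e^{-r\sqrt{1+t}}\Big).$$
Then $\Delta^2W=t^2W$. On $r=0$ we have $|W|=2t$ and
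$$MW=W_{rr}+\sigma W_{ss}=0,\qquad-VW=W_{rrr}+(2-\sigma)W_{rss}=0 .$$

Now use arc length $s$ and distance $r$ to the boundary as coordinates near a fixed point of $\partial\Omega$ that is not a corner. Let $\zeta$ be a fixed smooth cutoff in this chart, equal to $1$ near the point. For $\mu\in[5\Lambda/4,7\Lambda/4]$, put
$$W_\mu(s,r)=W\big(\mu s/\sqrt t,\ \mu r/\sqrt t\big),\qquad\psi=\zeta W_\mu .$$
On the support of $\zeta$,
\begin{equation}\label{layer}
\|r^i\partial^\alpha W_\mu\|_{L^2}\ll\Lambda^{|\alpha|-i-1/2}\qquad(i=0,1,\ |\alpha|\le2).
\end{equation}
Extend $Q$ bilinearly to complex functions, and let $\|w\|_\Lambda^2=\|w\|^2+\Lambda^{-4}Q(w,\overline w)$. By \eqref{interp}, we have $\|\partial^\beta w\|\ll\Lambda^{|\beta|}\|w\|_\Lambda$ for $|\beta|\le2$. We claim that
\begin{equation}\label{quasi}
Q(\psi,w)-\mu^4\int_\Omega\psi w\,dx\ll\Lambda^{5/2}\|w\|_\Lambda\qquad(w\in H^2(\Omega)).
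\end{equation}
Let $Q_0$ be the form of the flat half-plane in the variables $(s,r)$. Green's formula gives
$$Q_0(W_\mu,\zeta w)=\mu^4\iint W_\mu\,\zeta w\,ds\,dr .$$
The difference $Q(\psi,w)-Q_0(W_\mu,\zeta w)$ is a sum of integrals of $a_{\alpha\beta}\,\partial^\alpha W_\mu\,\partial^\beta w$ over the support of $\zeta$, with $|\alpha|,|\beta|\le2$. The coefficients are bounded, and they are $O(r)$ when $|\alpha|=|\beta|=2$. Also $dx=(1+O(r))\,ds\,dr$. So \eqref{quasi} follows from \eqref{layer}.

Write $\psi=\sum a_ju_j$. For a constant $H\ge1$, let $\psi'$ be the part of this sum with $|\lambda_j-\mu|>H$. If $\Lambda\ge4H$, these indices satisfy
$$|\lambda_j^4-\mu^4|\gg H\Lambda^3\big(1+\lambda_j^4/\Lambda^4\big).$$
In \eqref{quasi}, take $w=\sum\operatorname{sgn}(\lambda_j-\mu)\,\overline{a_j}\,u_j$, summed over the same indices. Then $\|w\|_\Lambda=\|\psi'\|_\Lambda$, and we get
$$H\Lambda^3\|\psi'\|_\Lambda^2\ll\Lambda^{5/2}\|\psi'\|_\Lambda .$$
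By \eqref{trace}, it follows that $\|\psi'\|_{L^2(\partial\Omega)}\ll\Lambda^{1/2}\|\psi'\|_\Lambda\ll H^{-1}$.

On the other hand, $\|\psi\|_{L^1(\Gamma)}\gg1$ and $\|\psi\|\ll\Lambda^{-1/2}$. Fixing $H$ large enough, we deduce that
$$1\ll\|\psi-\psi'\|_{L^1(\Gamma)}\le\sum_{|\lambda_j-\mu|\le H}|a_j|\,\|v_j\|_{L^1(\Gamma)}\ll\Lambda^{-1/2}\Big(\sum_{|\lambda_j-\mu|\le H}\|v_j\|^2_{L^1(\Gamma)}\Big)^{1/2}.$$
The proposition follows on summing over $\gg\Lambda$ values of $\mu$ spaced $3H$ apart.
\end{proof}

\section{Proof of the Nodal Domain Bounds}\label{proofs}
In \cite{GRS} and \cite{JZ}, sign changes are converted into nodal domains by Euler's formula for the nodal graph. We use instead the elementary bound of Davenport--Schinzel \cite{DS}, which needs no information on the structure of the nodal set.

\begin{lemma}\label{topology}
Every eigenfunction satisfies $\Sg(u)\le2b\,\N(u)$.
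\end{lemma}
\begin{proof}
We may assume that $\N(u)$ is finite. Let $x_1<\dots<x_q$ be points of one boundary curve at which $v$ takes non-zero values of alternating sign. By Taylor's formula in the normal direction, $u$ has the sign of $(-1)^mv(x_i)$ throughout the part of $\Omega$ near $x_i$. This part lies in one nodal domain $D_i$, and $D_i\ne D_{i+1}$.

The sequence $D_1,\dots,D_q$ has no subsequence $D,D',D,D'$ with $D\ne D'$. Otherwise, there would be two disjoint arcs on the same side of a Jordan curve whose endpoints interlace on that curve. Consequently, if $D_i$ occurs again later in the sequence, then $D_{i+1}$ is a first occurrence. So at most $\N(u)-1$ terms occur again later, and at most $\N(u)$ terms do not. Hence $q\le2\N(u)-1$.

For $x$ on this curve, let $q(x)$ be the greatest length of such an alternating sequence among the points of the curve up to and including $x$. This function is non-decreasing and takes at most $2\N(u)$ values. If $v(x)\ne0$, a longest sequence can be chosen to end at $x$. Therefore $q(x')>q(x)$ whenever $x'>x$ and $v(x)v(x')<0$. The level sets of $q$ are thus intervals on which $v$ does not change sign. Adding over the $b$ curves gives the lemma.
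\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $N=\lfloor2bK\rfloor$ and $J'=\{j\in J:\Sg(u_j)\le N\}$. By Lemma \ref{topology}, the set $J'$ contains every $j\in J$ with $\N(u_j)\le K$.

Suppose first that $N\le\Lambda$. Proposition \ref{lower}, Eq.~\eqref{fewsigns} and Proposition \ref{maximal} give
\begin{align*}
\#J'&\ll\Lambda^{1/2}+\Lambda^{1/2}\sum_{j\in J'}\|v_j\|^2_{L^1(\Gamma)}\\
&\le\Lambda^{1/2}+\Lambda^{1/2}\sum_{j\in J}A_N(v_j)^2\ll K\Lambda^{3/2}(\log\Lambda)^2 .
\end{align*}
If $N>\Lambda$, the same bound follows from $\#J\ll\Lambda^2$. The frequencies too small for our estimates account for $O(1)$ indices. Summing over dyadic $\Lambda\le\lambda_n\ll n^{1/2}$ proves the first assertion.

For the second, take $K=n^{1/4}(\log n)^{-2-\varepsilon}$ with $n$ large. This shows that the stated inequality fails for $O_\varepsilon\big(n(\log n)^{-\varepsilon}\big)$ indices $j\le n$.
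\end{proof}

\begin{proof}[Proof of Theorem \ref{edge}]
Since $\N(u_j)\ge1$, we may assume that $n$ is large. Take $\Lambda=\lambda_n/3\asymp n^{1/2}$, so that $J\subset\{1,\dots,n\}$. By Proposition \ref{edgeprop}, $J$ is non-empty. Let $N=\max_{j\in J}\Sg(u_j)$. If $N\le\Lambda$, then Proposition \ref{edgeprop}, Eq.~\eqref{fewsigns} and Proposition \ref{maximal} give
$$\Lambda^2\ll\sum_{j\in J}A_N(v_j)^2\ll\Lambda N\log^2(2\Lambda/N).$$
As $y\log^2(2/y)\to0$ when $y\to0$, the ratio $N/\Lambda$ is bounded below by a positive constant. Thus $N\gg n^{1/2}$ whether or not $N\le\Lambda$, and Lemma \ref{topology} completes the proof.
\end{proof}

\end{document}
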